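\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{titlesec,hyperref}
\titleformat{\subsection}{\it}{\thesubsection.\enspace}{1pt}{}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Non-uniqueness for the Oldroyd-B model with only stress tensor diffusion and for the unforced Euler equation in $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\hrule

\begin{abstract}
We study uniqueness for the 2-D Oldroyd-B model with no viscosity and with the stress diffusion $-\Delta\tau$. Small data in $H^s$, $s>2$, are known to generate a unique global solution. We show that this fails for every $s<2$: an arbitrarily small circular flow with zero initial stress generates a continuum of global solutions, although no force is applied. These solutions have vorticity in every $L^p$, $2\le p<\infty$, and their energy decays at the rate known for smooth solutions. The construction also applies to the unforced Euler equation, and shows that Yudovich's uniqueness theorem does not extend to $L^p$ vorticity for any finite $p$. There the initial vorticity is radial and bounded by $C|\ln|x||^{\gamma}$ with any $\gamma>1$, and this range of $\gamma$ is sharp for radial data. The proof carries an instability from infinitely small scales to a fixed scale through a chain of nearly resonant annular vortices.
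\end{abstract}

\tableofcontents

\section{Introduction}
We consider the generalized Oldroyd-B model without viscosity and without damping:
\begin{align}\label{eq1}
\left\{\begin{array}{l}
\partial_tu+u\cdot\nabla u+\nabla P=\dv\tau,\qquad \dv u=0,\\[1ex]
\partial_t\tau+u\cdot\nabla\tau+Q(\nabla u,\tau)+(-\Delta)^{\beta}\tau=D(u),\\[1ex]
u|_{t=0}=u_0,\quad\tau|_{t=0}=\tau_0.
\end{array}\right.
\end{align}
The unknowns are the velocity $u$, the pressure $P$ and the symmetric elastic stress $\tau$ of a viscoelastic fluid in $\R^2$, see \cite{Oldroyd,ER}. With $D(u)$ and $\Omega$ the symmetric and antisymmetric parts of $\nabla u$, the bilinear term is
$$Q(\nabla u,\tau)=\tau\Omega-\Omega\tau+b(D(u)\tau+\tau D(u)),\qquad b\in[-1,1].$$
Our results concern the critical case $\beta=1$. When the coupling is removed, the velocity solves the Euler equation, which reads, for the vorticity $\omega=\curl u$,
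\begin{align}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=K\omega:=\nabla^\perp\Delta^{-1}\omega .
\end{align}
A \emph{circular flow} is a field of the form $\Xi(|x|)x^\perp$. Every circular flow is a steady solution of \eqref{euler}.

\subsection{The Oldroyd-B model and the Euler equation}
With both viscosity and stress diffusion, P. Constantin and M. Kliegl \cite{CK} proved global regularity in the plane. The inviscid theory began with T. M. Elgindi and F. Rousset \cite{ER}. For \eqref{eq1} with $\frac12\le\beta\le1$, P. Constantin, J. Wu, J. Zhao and Y. Zhu \cite{CWZZ} constructed unique global solutions for small data in $H^s$, $s>2$. Their optimal decay was found by P. Wang, J. Wu, X. Xu and Y. Zhong \cite{WWXZ} and by Z. Luo, W. Luo and Z. Yin \cite{LLY}, the latter including $\beta=1$. G. Misio{\l}ek, J. Wu and M. Yu \cite{MWY} showed that these solutions depend on the data in a Lipschitz way, uniformly in time, with a loss of $2\beta-1$ derivatives.

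Existence survives at much lower regularity. W. Deng, Z. Luo and Z. Yin \cite{DLY} obtained global weak solutions for small $H^1$ data when $\beta=1$. C. Liang and Z. Luo \cite{LL} treated $\frac12<\beta<1$, recovered the optimal decay rates, and pointed out that the uniqueness of their solutions is unknown.

The same question is an old one for \eqref{euler}. Solutions with vorticity in $L^1\cap L^\infty$ are unique by the theorem of V. I. Yudovich \cite{Y63}, who later allowed $\|\omega\|_{L^p}$ to grow like $\ln p$ \cite{Y95}. For vorticity in $L^1\cap L^p$, $1<p<\infty$, solutions exist by R. J. DiPerna and A. J. Majda \cite{DM}. M. Vishik \cite{Vishik} proved that they need not be unique if an external force is added, see also \cite{ABC,CFMS}. Without a force, A. Bressan and R. Murray \cite{BM} gave numerical evidence of non-uniqueness, and E. Bru\`e, M. Colombo and A. Kumar \cite{BCK} proved it by convex integration for $p$ close to $1$. We know of no earlier unforced example with $p\ge2$, where every solution is transported by its flow and conserves energy.

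\subsection{Main results}
Our initial vorticity is a sum of concentric copies of one unstable annular vortex $V$:
\begin{align}\label{data}
\omega_0(x)=\sum_{n\ge n_0}M_nV(x/\ell_n),\qquad M_n=R^n,\qquad \ell_{n+1}/\ell_n\to0.
\end{align}
We disturb the $N$-th annulus and show that the disturbance reaches the $n$-th one before a time $\bar t_n$ which is independent of $N$. In the limit $N\to\infty$ the datum is radial but the solution is not, and its rotations are further solutions.

Let $\lambda$ be the unstable eigenvalue of $V$. As long as they are small, the amplitudes of the unstable modes approximately obey
$$\dot A_n=M_n(\lambda A_n+\chi\delta_nA_{n+1}),$$
where $\chi\neq0$ and $\delta_n$ is a power of $\ell_{n+1}/\ell_n$. The difficulty is that we lose track of the $(n+1)$-th annulus once $|A_{n+1}|$ reaches a fixed size $\varepsilon$. Its later motion continues to force $A_n$, and could cancel the signal already received.

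We prevent this by resonance. The controlled phase deposits in $A_n$ a signal of size $\delta_n\varepsilon/(R-1)$. Everything that happens afterwards changes this signal by at most $C\delta_n$, by conservation of the $L^1$ and $L^\infty$ norms alone. For $R$ close to $1$ the first contribution dominates. The argument tolerates small errors in the Biot--Savart law, and this allows us to include the elastic stress.

Several ingredients are borrowed. Breaking the symmetry of an unstable radial vortex, within the symmetry class of its largest unstable wave number, is the idea of \cite{Vishik}. Our vortex is a curved version of Rayleigh's triangular jet \cite{Rayleigh}, and smoothing a piecewise constant vortex follows \cite{CFMS}. The nonlinear estimate for one annulus is in the spirit of \cite{BGS}. That errors can travel from infinitely small scales in finite time was suggested by E. N. Lorenz \cite{Lorenz}. Inverse cascades of a different kind give non-uniqueness in \cite{Palasek,CP}.

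For comparison, we recall the known result above the Lipschitz threshold.
\begin{theo}\cite{CWZZ,LLY}\label{th1}
Let $\beta=1$ and $s>2$. If $u_0$ is divergence free, $\tau_0$ is symmetric and $\|(u_0,\tau_0)\|_{H^s}$ is small, then \eqref{eq1} has a unique solution in $C([0,\infty);H^s)$. If moreover $(u_0,\tau_0)\in\dot B^{-1}_{2,\infty}$, then $\|(u,\tau)\|_{H^s}\le C(1+t)^{-\frac12}$.
\end{theo}

We prove the following two theorems.
\begin{theo}\label{th2}
Let $\beta=1$, $b\in[-1,1]$, $s<2$ and $\varepsilon_0>0$. There is a compactly supported circular flow $u_0$, smooth away from the origin, with $\|u_0\|_{H^s}\le\varepsilon_0$, for which \eqref{eq1} with $\tau_0=0$ has a continuum of global solutions. Each of them satisfies
\begin{align}\label{class}
u\in C([0,\infty);W^{1,p}),\qquad \tau\in C([0,\infty);H^1)\cap L^\infty_{loc}([0,\infty);W^{1,\infty})\cap L^2_{loc}([0,\infty);W^{2,p})
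\end{align}
for all $p\in[2,\infty)$, and
\begin{align}\label{decay}
\|(u,\tau)(t)\|_{H^1}\le C(1+t)^{-\frac12}.
\end{align}
One of these solutions is invariant under rotations. No two of them agree on any interval $[0,T]$ with $T>0$.
\end{theo}

\begin{theo}\label{th3}
Let $\gamma>1$. There is a circular flow $u_0$, supported in the unit disc and smooth away from the origin, whose vorticity satisfies
\begin{align}\label{log}
|\omega_0(x)|\le C\ln^{\gamma}(e/|x|),
\end{align}
and for which \eqref{euler} has, besides the steady solution, a continuum of global solutions. They belong to $C([0,\infty);W^{1,p})$ for all $p\in[2,\infty)$, they conserve energy, and their vorticity is compactly supported and transported by a measure preserving flow. No two of them agree on any interval $[0,T]$ with $T>0$.

In contrast, a circular flow supported in the unit disc which satisfies \eqref{log} with $\gamma=1$ is the only solution in $L^\infty_{loc}([0,\infty);H^1\cap L^\infty)$ with its initial value.
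\end{theo}

\begin{rema}\label{rem1}
The solution of Theorem \ref{th1} coincides with any solution in the class \eqref{class} that has the same data, see the end of Section 5. Hence $s=2$ is the threshold for uniqueness. We do not decide the endpoint $s=2$. Nor do we treat $\beta<1$, where the stress acts on $u$ as a dissipation of positive order.
\end{rema}

\begin{rema}
All solutions in Theorem \ref{th3} satisfy $\|\omega(t)\|_{L^p}=\|\omega_0\|_{L^p}\le Cp^\gamma$ for $1\le p<\infty$. They are limits of smooth solutions of \eqref{euler} whose initial vorticities converge to $\omega_0$ in each of these spaces. So neither the conservation laws nor approximation by smooth solutions selects one of them.
\end{rema}

Section 2 collects standard tools. In Section 3 we construct the vortex $V$ and estimate its response to an external field. In Section 4 we pass the instability from each annulus to the next. Theorems \ref{th2} and \ref{th3} are proved in Sections 5 and 6.

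\section{Preliminaries}
We write $(r,\theta)$ for polar coordinates and set
$$\CC=\{\tfrac12\le|x|\le3\},\qquad\CC'=\{\tfrac34\le|x|\le\tfrac52\},\qquad\|F\|=\|F\|_{C^1(\CC)}.$$
A function, vector field or tensor field is \emph{$m$-fold} if it is unchanged by the rotation of angle $2\pi/m$.

\begin{lemm}\cite{DL}\label{transport}
Let $u\in L^\infty(0,T;H^1\cap L^\infty)$ be divergence free. It has a measure preserving flow $X_t$, with $\dot X_t=u(t,X_t)$ for almost every starting point. If $2\le p<\infty$, $h_0\in L^p$ and $g\in L^1(0,T;L^p)$, then $\partial_th+u\cdot\nabla h=g$, $h(0)=h_0$, has a unique weak solution in $L^\infty(0,T;L^p)$. It lies in $C([0,T];L^p)$ and satisfies $h(t,X_t)=h_0+\int_0^tg(t',X_{t'})dt'$.
\end{lemm}

\begin{lemm}\label{multipole}
Let $m\ge3$ and let $h\in L^1\cap L^\infty$ be $m$-fold. Then $\|Kh\|_{L^\infty}\le C\|h\|_{L^1}^{1/2}\|h\|_{L^\infty}^{1/2}$, and $|Kh(x)|+|x||\nabla Kh(x)|$ is bounded by
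\begin{itemize}
\item[(i)] $C\rho^m\|h\|_{L^1}|x|^{-m-1}$ for $|x|\ge2\rho$, if $\int h=0$ and $\supp h\subset\{|x|\le\rho\}$;
\item[(ii)] $C\|Kh\|\,|x|^{-m-1}$ for $|x|\ge2$, if $\int h=0$ and $\supp h\subset\{|x|\le\frac14\}$;
\item[(iii)] $C\|h\|_{L^1}|x|^2$ for $|x|\le\frac14$, if $\supp h\subset\CC$.
\end{itemize}
\end{lemm}
\begin{proof}
The first bound is classical. In complex notation $\overline{Kh}(z)=\frac1{2\pi i}\int\frac{h(y)}{z-y}dy$, and $\int y^jh\,dy=0$ unless $m$ divides $j$. Expanding the kernel in powers of $y/z$ or of $z/y$ gives (i) and (iii). For (ii), apply the maximum principle to the bounded holomorphic function $z^{m+1}\overline{Kh}$ in $|z|\ge1$, and then Cauchy's estimate.
\end{proof}

\begin{lemm}\cite[Chapter V]{EN}\label{semigroup}
Let $L$ be the sum of a skew-adjoint operator and a compact operator on a Hilbert space, and let $\sigma_1>0$. The spectrum of $L$ in $\{\re\lambda\ge\sigma_1\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. If $\Pi$ is the associated spectral projection, then $e^{sL}(I-\Pi)$ has norm at most $Ce^{\sigma_1s}$ for $s\ge0$.
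\end{lemm}

The linear growth of the constants in the next lemma is the usual one for Calder\'on--Zygmund operators. It follows from the weak $L^1$ bound by interpolation and duality.
\begin{lemm}\cite{FR}\label{CZ}
Let $2\le p<\infty$. If $u\in H^1$ is divergence free, then $\|\nabla u\|_{L^p}\le Cp\|\curl u\|_{L^p}$. If $\tau(t)=\int_0^te^{(t-t')\Delta}f(t')dt'$, then
$$\|\nabla^2\tau\|_{L^p((0,t)\times\R^2)}\le Cp\|f\|_{L^p((0,t)\times\R^2)}.$$
Here $C$ is an absolute constant.
\end{lemm}

\section{An unstable annular vortex}
Let $V\in C_c^\infty(\{1<|x|<2\})$ be radial with $\int V=0$. Then $KV=\Xi(r)x^\perp$, where $\Xi=r^{-2}\int_0^rVr'dr'$ is also supported in $1<r<2$. The linearization of \eqref{euler} at $V$ is
$$Lw=-\Xi\,\partial_\theta w-Kw\cdot\nabla V .$$
We let it act on the space $L^2_m$ of $m$-fold $L^2$ functions supported in $\CC$, where it is skew-adjoint up to a compact operator. In Sections 3 and 4, the letter $s$ denotes a rescaled time.

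\begin{prop}\label{prop1}
There exist such a $V$, an integer $m\ge3$, a number $\lambda$ with $\sigma=\re\lambda>0$, an eigenfunction $\phi=g(r)e^{im\theta}\in C_c^\infty(\{1<|x|<2\})$ with $L\phi=\lambda\phi$, and a functional
$$a(w)=\int_{\CC}w\,g_*(r)e^{-im\theta}dx,\qquad g_*\in L^\infty,$$
with the following properties. For $\zeta\in\mathbb C$, real $w\in L^2_m$ and $s\ge0$,
\begin{align}\label{3a}
a(\re(\zeta\phi))=\zeta,\qquad\|e^{sL}w-\re(e^{\lambda s}a(w)\phi)\|_{L^2}\le Ce^{\sigma s/2}\|w\|_{L^2}.
\end{align}
For $|x|\ge2$, the field $K\phi$ agrees with a field $\Phi$ which is smooth on $\R^2\setminus\{0\}$ and homogeneous of degree $-m-1$, and
\begin{align}\label{3b}
-a(\re(\zeta\Phi)\cdot\nabla V)=\chi\zeta\qquad\text{with a constant }\chi\neq0.
\end{align}
\end{prop}
\begin{proof}
For $k\ge1$ put $\Gamma_k(r,r')=\min(r/r',r'/r)^k$ and $\Gamma_kg=\int\Gamma_k(\cdot,r')g(r')r'dr'$. The stream function of $g(r)e^{ik\theta}$ is $-\frac1{2k}(\Gamma_kg)e^{ik\theta}$. Hence $iL$ acts on this mode by
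\begin{align}\label{3c}
g\mapsto k\Xi g+\frac{V'}{2r}\Gamma_kg .
\end{align}
An eigenvalue $c$ of \eqref{3c} gives the eigenvalue $-ic$ of $L$, whose real part is $\im c$. Negative modes are obtained by conjugation, and $L$ vanishes on radial functions.

\emph{Step 1: a piecewise constant vortex.} Let $k_0\ge4$ be an integer, $r_j=1+j/k_0$ for $j=1,2,3$, and $\mu=(r_2^2-r_1^2)/(r_3^2-r_2^2)<1$. Let $V_0$ equal $2$ on $(r_1,r_2)$, $-2\mu$ on $(r_2,r_3)$, and $0$ elsewhere. It has integral zero, and its jumps are $2J_j$ with $J=(1,-1-\mu,\mu)$. Its angular velocity satisfies $\Xi_0(r_1)=\Xi_0(r_3)=0$ and $\Xi_0(r_2)=1-r_1^2/r_2^2$. Consider the real $3\times3$ matrices
$$(B_k)_{jl}=k\Xi_0(r_j)\mathbf 1_{j=l}+J_j\Gamma_k(r_j,r_l).$$
As $k_0\to\infty$,
$$B_{k_0}\to\begin{pmatrix}1&e^{-1}&e^{-2}\\-2e^{-1}&0&-2e^{-1}\\e^{-2}&e^{-1}&1\end{pmatrix}.$$
On vectors with equal first and third entries, the limit has characteristic polynomial $c^2-(1+e^{-2})c+4e^{-2}$. Its roots are not real, because $1+e^{-2}<4e^{-1}$. Fix $k_0$ so large that $B_{k_0}$ has a non-real eigenvalue.

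Now let $k\to\infty$. The off-diagonal entries of $B_k$ tend to zero, and the diagonal entries are $1$, $k\Xi_0(r_2)-1-\mu$ and $\mu$. So the Gershgorin discs are eventually disjoint, and the eigenvalues are then real. Let $m\ge k_0$ be the largest $k$ for which $B_k$ has a non-real eigenvalue. Being real and of size three, $B_m$ has exactly one eigenvalue $c_0$ in the upper half plane, and it is simple. Put $\sigma_0=\im c_0$.

\emph{Step 2: smoothing.} Take an even $\varrho\in C_c^\infty(-1,1)$ with $\varrho\ge0$ and $\int\varrho=1$. For small $h>0$ set
$$V_h(r)=2\sum_jJ_j\int_{-\infty}^{(r^2-r_j^2)/h}\varrho(z)dz,\qquad r_j(z)=(r_j^2+hz)^{1/2}.$$
Then $\int V_h\,dx=0$, and $\Xi_h\to\Xi_0$ uniformly. If $c\notin\R$, then $c-k\Xi_h$ is bounded away from zero. By induction along a Jordan chain, every generalized eigenfunction of \eqref{3c} for $c$ is therefore a bounded multiple of $V_h'$. Write it as $g(r_j(z))=\frac2h\varrho(z)f_j(z)$. In terms of $f\in L^2(\varrho\,dz)^3$, the operator \eqref{3c} becomes
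$$(B_{k,h}f)_j(z)=k\Xi_h(r_j(z))f_j(z)+J_j\sum_l\int\Gamma_k(r_j(z),r_l(z'))f_l(z')\varrho(z')dz'.$$

The first term and the terms with $l=j$ form a self-adjoint operator. The remaining terms tend to zero in norm as $k\to\infty$, uniformly for small $h$. So there is $k_1$ such that $B_{k,h}$ has no spectrum in $\{\im c\ge\sigma_0/4\}$ for $k\ge k_1$.

For each fixed $k$, $B_{k,h}\to B_{k,0}$ in norm as $h\to0$. The limit equals $B_k$ on constant vectors, and is real and diagonal on vectors of mean zero. By the stability of separated parts of the spectrum \cite[Chapter IV]{Kato}, we can fix $h$ with the following property. Among all $B_{k,h}$ with $k=m,2m,\dots$, the only spectrum in $\{\im c\ge\sigma_0/4\}$ is an algebraically simple eigenvalue $c$ of $B_{m,h}$, and $\im c>\sigma_0/2$.

Take $V=V_h$ and $\lambda=-ic$. Lemma \ref{semigroup} with $\sigma_1=\sigma/2$ gives \eqref{3a}, where $\frac12a(\cdot)\phi$ is the spectral projection in the mode $m$.

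\emph{Step 3: the coupling constant.} The function $\psi=\Gamma_mg$ satisfies
$$g=\frac{V'\psi}{2r(c-m\Xi)},\qquad\psi''+\frac{\psi'}r-\frac{m^2\psi}{r^2}=-2mg .$$
This is a linear ordinary differential equation for $\psi$ with smooth coefficients on $r>0$. Hence $g$ is smooth, and $\psi$ cannot vanish on an interval. In particular,
$$\psi=\mu_+r^{-m}\ \ (r\ge2),\qquad\psi=\mu_-r^m\ \ (r\le1),\qquad\mu_\pm=\int g\,r^{1\pm m}dr\neq0,$$
and $\Phi=-\frac{\mu_+}{2m}\nabla^\perp(r^{-m}e^{im\theta})$.

Since $\Gamma_m$ is symmetric, $\psi/(c-m\Xi)$ is an eigenfunction, for the eigenvalue $c$, of the transpose of \eqref{3c} with respect to $r\,dr$. By simplicity, $g_*$ is a nonzero multiple of it. As $\Phi\cdot\nabla V=\frac{i\mu_+}{2r}r^{-m}V'e^{im\theta}$, the identity in \eqref{3b} holds with $\chi$ a nonzero multiple of
$$\mu_+\int\frac{\psi}{c-m\Xi}\,\frac{V'}{2r}\,r^{1-m}dr=\mu_+\mu_-\neq0.\qedhere$$
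\end{proof}

We keep this vortex from now on. The next lemma describes its response to a smooth external field $F$ and a rough error $E$.

\begin{lemm}\label{ring}
There are $c_1,C_1>0$ with the following property. Let $W$ be transported on $[0,S]$ by a divergence free $m$-fold field $U\in L^\infty(0,S;H^1\cap L^\infty)$, with $W(0)=V+\re(\zeta\phi)$ and $\supp W\subset\CC$. Suppose that $U=KW+F+E$ on $\CC$, where $F\in C([0,S];C^1(\CC))$ is $m$-fold and has a stream function. Set
\begin{gather*}
Z(s)=e^{\sigma s}|\zeta|+\int_0^se^{\sigma(s-s')}\|F\|ds',\qquad A(s)=e^{\lambda s}\zeta-\int_0^se^{\lambda(s-s')}a(F\cdot\nabla V)ds',\\
\eta=e^{C_1S}\int_0^S\|E\|_{L^\infty(\CC)}ds .
\end{gather*}
If $\sup_s\|F\|+Z(S)+\eta\le c_1$, then on $[0,S]$ we have $\supp W\subset\CC'$ and
\begin{align}
\|W-V\|_{L^2}&\le C(Z+\eta),\label{3d}\\
\|W-V-\re(A\phi)\|_{L^2}&\le C\Big(Z^2+\int_0^se^{\sigma(s-s')/2}\|F\|ds'+\eta\Big).\label{3e}
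\end{align}
\end{lemm}
\begin{proof}
We first omit $E$. Cut off the stream function of $F$ radially outside $\CC'$. Let $\widetilde W=V+w$ be the $W^{1,4}$ solution of $\partial_s\widetilde W+(K\widetilde W+F)\cdot\nabla\widetilde W=0$ with $\widetilde W(0)=W(0)$. It exists as long as its $W^{1,4}$ norm is finite, by the usual local theory for \eqref{euler}. With $v=Kw+F$,
$$(\partial_s+\Xi\partial_\theta+v\cdot\nabla)w=-v\cdot\nabla V .$$

For a small $\iota>0$, put $Y=\|\partial_\theta w\|_{L^4}+\iota\|\partial_rw\|_{L^4}$. We work on a maximal interval on which $\supp w\subset\CC'$ and $Y+\int_0^sY$ stays below a small constant. The operator $\Xi\partial_\theta$ commutes with $\partial_\theta$, and its commutator with $\partial_r$ is $\pm\Xi'\partial_\theta$. Thus
$$Y'\le C\iota Y+C_\iota\|v\|Y+C\|v\|_{W^{1,4}(\CC)}.$$
We have $\|v\|\le C_\iota(Y+\|F\|)$ and
$$\|Kw\|_{W^{1,4}(\CC)}\le C\|w\|_{L^4}\le C\|w\|_{L^2}^{2/3}\|\nabla w\|_{L^4}^{1/3}.$$
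Fixing $\iota$ small and using Young's inequality, we get
\begin{align}\label{3f}
Y'\le\tfrac\sigma2Y+C(\|w\|_{L^2}+\|F\|).
\end{align}

On the other hand, $\partial_sw=Lw-F\cdot\nabla V-v\cdot\nabla w$, and $e^{sL}$ has norm at most $Ce^{\sigma s}$. Duhamel's formula and \eqref{3f} give
$$\|w(s)\|_{L^2}+Y(s)\le CZ(s)+C\int_0^se^{\sigma(s-s')}(Y+\|F\|)Y\,ds'.$$
Since $e^{-\sigma s}Z$ is nondecreasing and $\int_0^s\|F\|\le Z$, Gronwall's lemma yields $\|w\|_{L^2}+Y\le CZ$. Consequently $\int_0^s(Y+\|F\|)\le CZ(s)$, and the radial displacement of the support is at most $CZ$. For small $c_1$ the maximal interval is thus $[0,S]$. The nonlinear term in Duhamel's formula is at most $CZ^2$. Applying \eqref{3a} to the linear terms, we obtain \eqref{3d} and \eqref{3e} for $\widetilde W$, without $\eta$.

Finally,
$$(\partial_s+U\cdot\nabla)(W-\widetilde W)=-(K(W-\widetilde W)+E)\cdot\nabla\widetilde W .$$
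Here $\|\nabla\widetilde W\|_{L^4}\le C$ and $\|K(W-\widetilde W)\|_{L^\infty}\le C\|W-\widetilde W\|_{L^4}$. By Lemma \ref{transport} and Gronwall's lemma, $\|W-\widetilde W\|_{L^4}$ and its time integral are at most $C\eta$, for a suitable $C_1$. This proves \eqref{3d} and \eqref{3e}. It also bounds the radial displacement of $\supp W$ by $C(Z+\eta)$.
\end{proof}

\section{Transfer of the instability to larger scales}
In this section $C$ depends only on the objects in Proposition \ref{prop1}. Two constants $0<\varepsilon<1<\Lambda$, with the same dependence, will be fixed in the proof. We set
$$R=1+\varepsilon/\Lambda,\qquad M_n=R^n .$$
Given lengths $\ell_n>0$, define
$$q_n=\frac{\ell_{n+1}}{\ell_n},\qquad\delta_n=Rq_n^{m+2},\qquad\bar t_n=\frac{m+2}\sigma\sum_{k\ge n}\frac{\ln(1/q_k)}{M_k},\qquad T_n=M_n\bar t_n .$$
We call $(\ell_n)$ \emph{admissible} if $q_n$ decreases to zero, the series converges, and $q_{n-1}T_n\to0$. In that case $\bar t_n\to0$ and $T_n\to\infty$.

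For $N\ge n_0$, we truncate \eqref{data} and disturb its last annulus:
\begin{align}\label{dataN}
\omega_0^N(x)=\sum_{k=n_0}^{N-1}M_kV(x/\ell_k)+M_N\big(V+\Lambda\delta_N\re\phi\big)(x/\ell_N).
\end{align}
Let $u\in L^\infty(0,1;H^1\cap L^\infty)$ be any divergence free $m$-fold field. Let $\omega_k(t)$ be the $k$-th term of \eqref{dataN} transported by $u$. By Lemma \ref{transport}, it is $m$-fold, has integral zero, and keeps its $L^1$ and $L^\infty$ norms. The \emph{defect}
$$d=u-\sum_{k=n_0}^NK\omega_k$$
vanishes if $u$ solves \eqref{euler} with the datum \eqref{dataN}. We measure the departure from radial symmetry at the scale $\ell_n$ by
$$a_n(h)=a\big(M_n^{-1}h(\ell_n\,\cdot)\big),\qquad h\in L^2(\R^2).$$

\begin{prop}\label{prop2}
Let $(\ell_n)$ be admissible, and let $\eta_n\ge0$ satisfy $\eta_ne^{BT_n}\to0$ for every $B>0$. Let $n_0$ be large enough, depending only on these two sequences, and let $N\ge n_0$. If
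\begin{align}\label{defect}
\int_0^{\bar t_n}\ell_k^{-1}\|d(t)\|_{L^\infty(|x|\le3\ell_k)}dt\le\eta_n\qquad\text{for }n_0\le k\le n\le N,
\end{align}
then for every $n\in[n_0,N]$ there is a time $t_n\le\bar t_n$ with $|a_n(\sum_k\omega_k(t_n))|\ge\varepsilon/4$.
\end{prop}
\begin{proof}
We choose $\varepsilon$ small and $\Lambda$ large, and afterwards $n_0$ large. Put
$$\kappa=\sup_{k\ge n_0}q_{k-1}T_k,$$
which tends to zero as $n_0\to\infty$. We may assume that $\bar t_{n_0}\le1$, $\Lambda\le\kappa^{-1/2}$, and $T_k\ge1$ for $k\ge n_0$.

\emph{Step 1: interaction of the annuli.} Define $W_k(t,y)=M_k^{-1}\omega_k(t,\ell_ky)$, $w_k=W_k-V$, and
$$(I_k,O_k,E_k)(t,y)=\frac1{M_k\ell_k}\Big(\sum_{j>k}K\omega_j,\ \sum_{j<k}K\omega_j,\ d\Big)(t,\ell_ky),\qquad F_k=I_k+O_k .$$
In the time variable $M_kt$, the function $W_k$ is transported by $KW_k+F_k+E_k$.

We say that the flow is \emph{$n$-separated} at a given time if $\supp W_k\subset\CC$ for $k\le n$, and $\supp\omega_j\subset\{|x|\le\ell_n/4\}$ for $j>n$. Recall that $KV$ vanishes outside $1<|y|<2$. At such a time, Lemma \ref{multipole} (iii) and (i) give
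\begin{align}\label{4a}
\|O_k\|\le Cq_{k-1}\max_{j<k}\|w_j\|_{L^2},\qquad\|I_k\|\le Cq_k^2\qquad(k\le n).
\end{align}
In particular $\|F_k\|\le C\kappa$.

For $k<n$ we have $I_k(y)=Rq_k(Kw_{k+1}+I_{k+1})(y/q_k)$ on $\CC$, while $Rq_k\Phi(y/q_k)=\delta_k\Phi(y)$. So Lemma \ref{multipole} (i) and (ii) give, for every $\zeta\in\mathbb C$,
\begin{align}\label{4b}
\|I_k-\delta_k\re(\zeta\Phi)\|\le C\delta_k\big(\|w_{k+1}-\re(\zeta\phi)\|_{L^2}+\|I_{k+1}\|\big)\qquad(k<n).
\end{align}
Iterating this with $\zeta=0$ and adding the bound for $O_k$, we find
\begin{align}\label{4c}
\|F_k\|\le Cq_{k-1}\Big(\max_{j\le n}\|w_j\|_{L^2}+\|I_n\|\Big)\qquad(k<n).
\end{align}

\emph{Step 2: the induction.} We prove the following statement for $n=N,N-1,\dots,n_0$.

\smallskip
\noindent$(P_n)$ There are $t_n\le\bar t_n$ and $\zeta_n\in\mathbb C$, with $\sigma M_nt_n\ge\ln(1/q_n)$ and $\varepsilon/2\le|\zeta_n|\le2\varepsilon$, such that the flow is $n$-separated on $[0,t_n]$, $|a(w_n(t_n))|\ge\varepsilon/4$, and
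\begin{align}\label{4d}
M_n\int_0^{t_n}e^{\sigma M_{n-1}(t_n-t)}\Big(\big\|w_n-\re(\zeta_ne^{\lambda M_n(t-t_n)}\phi)\big\|_{L^2}+\|I_n\|\Big)dt\le1 .
\end{align}

\noindent This implies the proposition, because $a(V)=0$ and only $\omega_n(t_n)$ meets $\ell_n\CC$.

Assume that $n=N$, or that $(P_{n+1})$ holds. We use the time $s=M_nt$, and write $q=q_n$ and $\delta=\delta_n$. If $n=N$, set $s_0=0$ and $\Theta=\Lambda$. Otherwise set $s_0=M_nt_{n+1}$ and
\begin{align}\label{4e}
\Theta=\chi\zeta_{n+1}\int_0^{s_0}e^{\lambda(R-1)(s-s_0)}ds=\chi\zeta_{n+1}\frac{1-e^{-\lambda(R-1)s_0}}{\lambda(R-1)} .
\end{align}
Since $\sigma s_0\ge\frac12\ln(1/q_{n+1})$, the last exponential has modulus at most $\frac12$ when $n_0$ is large. In both cases, therefore,
\begin{align}\label{4f}
C^{-1}\Lambda\le|\Theta|\le C\Lambda .
\end{align}
We take $\Lambda$ so large that $|\Theta|\ge1$. Define the weight $z$ and the time $s_1$ by
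$$z(s)=\delta e^{\sigma(s-s_0)},\qquad|\Theta|z(s_1)=\varepsilon .$$
For large $n_0$ we have
\begin{align}\label{4g}
\ln(1/q)\le\sigma(s_1-s_0)\le(m+2)\ln(1/q).
\end{align}
Hence $t_n:=s_1/M_n$ satisfies both bounds required in $(P_n)$. In particular $s_1\le T_n$.

Let $[0,S]$ be the largest subinterval of $[0,s_1]$ on which the flow is $n$-separated and
\begin{align}\label{4h}
\max_{k\le n}\|w_k(s)\|_{L^2}\le\kappa^{-1/2}z(s).
\end{align}
These conditions hold with room to spare at $s=0$. The supports move with bounded speed, and each $w_k$ is continuous in $L^2$. So $S=s_1$ will follow once we improve both conditions on $[0,S]$. Note that $\kappa\ge q\ge e^{-CT_n}$ and $z(0)\ge e^{-CT_n}$. By the hypothesis on $\eta_n$, we may thus assume
\begin{align}\label{4i}
\eta_ne^{C_1T_n}\le\kappa^{1/2}z(0)\le q .
\end{align}

\emph{Step 3: the field of the inner annuli.} If $n=N$, then $I_n=0$, and we put $\widetilde I=0$. Otherwise write
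$$I_n=\delta\re\big(\zeta_{n+1}e^{\lambda R(s-s_0)}\Phi\big)\mathbf 1_{s\le s_0}+\widetilde I .$$
Before $s_0$ the flow is $(n+1)$-separated. So \eqref{4b} with $k=n$, together with \eqref{4d} at level $n+1$, gives
\begin{align}\label{4j}
\int_0^{s_0}\frac{\|\widetilde I\|}{z}ds\le C .
\end{align}

After $s_0$ we only control the size of the supports. Let $y(s)$ be a trajectory carrying one of the $\omega_j$ with $j>n$, in the variable $y=x/\ell_n$. Then $|y(s_0)|\le3q$. By Lemma \ref{multipole}, the annuli $j>n$ contribute at most $C\sum_{j>n}M_j\ell_j/(M_n\ell_n)\le Cq$ to its speed. The annuli $j\le n$ contribute at most $C|y|^2$. By \eqref{defect} and \eqref{4i}, the defect displaces it by at most $q$. As long as $|y|^2\le q$, it follows that
$$|y(s)|\le Cq(1+s-s_0).$$
By \eqref{4g}, the right-hand side is less than $\sqrt q$ for large $n_0$. So the bound holds up to $S$, and the inner supports stay strictly inside $|y|<\frac14$.

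In these variables the inner vorticity has integral zero and $L^1$ norm at most $Cq^2$. Lemma \ref{multipole} (i) now gives
\begin{align}\label{4k}
\|\widetilde I(s)\|\le C\delta(1+s-s_0)^m\qquad(s_0<s\le S).
\end{align}
Combining \eqref{4j} and \eqref{4k}, and integrating the explicit term of $I_n$, we obtain
\begin{align}\label{4l}
\int_0^S\frac{\|\widetilde I\|}zds\le C,\qquad\int_0^S\frac{\|I_n\|}zds\le C+\frac{C\varepsilon}{R-1}\le C\Lambda .
\end{align}
It is essential that the first bound does not involve $\Lambda$.

\emph{Step 4: the outer annuli.} From \eqref{4a} and \eqref{4h},
\begin{align}\label{4m}
\int_0^S\frac{\|O_n\|}zds\le Cq_{n-1}T_n\kappa^{-1/2}\le C\kappa^{1/2}.
\end{align}
Let $Z_k$ be the quantity $Z$ of Lemma \ref{ring} for $W_k$, regarded as a function of our time $s$. By \eqref{4l}, \eqref{4m} and \eqref{4f},
\begin{align}\label{4n}
Z_n(s)\le C\Lambda z(s)\le C\varepsilon e^{\sigma(s-s_1)} .
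\end{align}
This includes the initial disturbance when $n=N$.

For $k<n$, the growth rate in the time $s$ is $\sigma M_k/M_n\le\sigma$, and $M_kT_n/M_n\le T_k$. So \eqref{4c}, \eqref{4h} and \eqref{4l} give
$$Z_k(s)\le z(s)\frac{M_k}{M_n}\int_0^s\frac{\|F_k\|}zds'\le Cz(s)\frac{M_k}{M_n}q_{k-1}\big(T_n\kappa^{-1/2}+\Lambda\big)\le C\kappa^{1/2}z(s).$$
For every $k\le n$, the quantity $\eta$ of Lemma \ref{ring} is at most $\kappa^{1/2}z(0)$, by \eqref{defect} and \eqref{4i}.

If $\varepsilon$ is small and $n_0$ is large, the lemma therefore applies to all $W_k$ with $k\le n$. It gives $\supp W_k\subset\CC'$ and
$$\|w_k\|_{L^2}\le C\Lambda z\le\tfrac12\kappa^{-1/2}z .$$
Together with Step 3, this shows that $S=s_1$.

\emph{Step 5: the signal is not cancelled.} Let $A$ be the amplitude of Lemma \ref{ring} for $W_n$. By \eqref{3b} and \eqref{4e}, for $s_0\le s\le s_1$,
$$A(s)=\delta e^{\lambda(s-s_0)}\big(\Theta+\vartheta(s)\big),\qquad\vartheta(s)=-\frac1\delta\int_0^se^{-\lambda(s'-s_0)}a\big((\widetilde I+O_n)\cdot\nabla V\big)ds'.$$
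By \eqref{4l} and \eqref{4m}, $|\vartheta|\le C$. In view of \eqref{4f}, we can fix $\Lambda$ so that $|\vartheta|\le|\Theta|/2$. Then $\zeta_n:=A(s_1)$ satisfies $\varepsilon/2\le|\zeta_n|\le2\varepsilon$.

It remains to verify \eqref{4d} and the lower bound for $a(w_n)$. For $s_0\le s\le s_1$, the estimates \eqref{4k}--\eqref{4m} imply
$$|\vartheta(s)-\vartheta(s_1)|+\int_0^se^{-\sigma(s-s')/2}\frac{\|F_n\|}{z}ds'\le C\big(\Lambda e^{-\sigma(s-s_0)/2}+\kappa^{1/2}\big).$$
We insert this and \eqref{4n} in \eqref{3e}, and obtain
\begin{align}\label{4o}
\big\|w_n-\re(\zeta_ne^{\lambda(s-s_1)}\phi)\big\|_{L^2}+\|I_n\|\mathbf 1_{s>s_0}\le C\varepsilon^2e^{2\sigma(s-s_1)}+C\varepsilon e^{\sigma(s-s_1)}\big(e^{-\sigma(s-s_0)_+/2}+\kappa^{1/2}\big).
\end{align}
Here the bound for $I_n$ comes from \eqref{4k}. The inequality also holds for $s\le s_0$, by \eqref{3d} and \eqref{4n}.

The weight in \eqref{4d} is $e^{\sigma(s_1-s)/R}$. With $\Delta s=s_1-s_0$, the weighted integral of the right-hand side of \eqref{4o} is at most
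\begin{align}\label{4p}
C\varepsilon^2+C\varepsilon\int_0^\infty e^{-\sigma(1-1/R)\xi}\big(e^{-\sigma(\Delta s-\xi)_+/2}+\kappa^{1/2}\big)d\xi .
\end{align}
The remaining part of \eqref{4d} is estimated by \eqref{4l}:
\begin{align}\label{4q}
\int_0^{s_0}e^{\sigma(s_1-s)/R}\|I_n\|ds\le C\Lambda\delta e^{\sigma\Delta s/R}\le C\varepsilon e^{-\sigma(1-1/R)\Delta s}.
\end{align}
Now $R>1$ is fixed and $\sigma\Delta s\ge\ln(1/q_{n_0})$. So the integral in \eqref{4p} and the right-hand side of \eqref{4q} tend to zero as $n_0\to\infty$, uniformly in $n$ and $N$. This proves \eqref{4d} for small $\varepsilon$ and large $n_0$.

At $s=s_1$, \eqref{4o} gives
$$|a(w_n)-\zeta_n|\le C\varepsilon\big(\varepsilon+q^{1/2}+\kappa^{1/2}\big)\le\varepsilon/4 .$$
Hence $(P_n)$ holds.
\end{proof}

\section{Non-uniqueness with $\beta=1$}
We first construct solutions of \eqref{eq1}, keeping track of the dependence of their $L^p$ bounds on $p$. The $H^1$ estimate is the known one, see \cite{CWZZ,DLY}. We include it so that all the properties we need hold for the same solution.

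\begin{prop}\label{prop3}
There are absolute constants $c_2,C_2>0$ with the following property. Let $u_0\in L^1\cap\bigcap_kH^k$ be divergence free, with vorticity $\omega_0$ and
$$\|u_0\|_{L^1}+\|u_0\|_{H^1}+\|\omega_0\|_{L^4}\le c_2 .$$
Then \eqref{eq1} with $\beta=1$ and $\tau_0=0$ has a global solution satisfying \eqref{class}, and \eqref{decay} with an absolute constant. It is invariant under every rotation which leaves $u_0$ invariant. For $p\ge4$, its norms in \eqref{class} on $[0,T]$ are bounded in terms of $p$, $T$ and $\|\omega_0\|_{L^p}$, and
\begin{align}\label{5a}
\int_0^t\|\nabla^2\tau\|_{L^p}dt'\le C_2p^2t\,(1+\|\omega_0\|_{L^p})\qquad\text{for }0\le t\le\frac1{C_2p^2}.
\end{align}
\end{prop}
\begin{proof}
Add $\nu\Delta u$ to the velocity equation, with $0<\nu\le1$. The resulting parabolic system has a unique local smooth solution $U=(u,\tau)$, which inherits the rotational symmetries of $u_0$. All bounds below are independent of $\nu$.

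\emph{The $H^1$ bound.} Let $G=-u\cdot\nabla\tau-Q(\nabla u,\tau)$ and $\mathcal D=\|\nabla u\|_{L^2}^2+\|\nabla\tau\|_{H^1}^2$. The Gagliardo--Nirenberg inequalities give
$$\|G\|_{L^2}+\|u\|_{L^4}^2\le C\|U\|_{H^1}\mathcal D^{1/2},\qquad|\langle G,\tau\rangle|\le C\|U\|_{H^1}\mathcal D .$$
Since $\langle u\cdot\nabla u,\Delta u\rangle=0$ in the plane, we obtain
\begin{align*}
\frac d{dt}\|U\|_{H^1}^2+2\|\nabla\tau\|_{H^1}^2&\le C\|U\|_{H^1}\mathcal D,\\
\frac d{dt}\langle u,\dv\tau\rangle+\frac14\|\nabla u\|_{L^2}^2&\le C\|\nabla\tau\|_{H^1}^2+C\|U\|_{H^1}\mathcal D .
\end{align*}
For a small $k>0$, the functional $\mathcal E=\|U\|_{H^1}^2+k\langle u,\dv\tau\rangle$ is equivalent to $\|U\|_{H^1}^2$. If $c_2$ is small, it satisfies
\begin{align}\label{5b}
\mathcal E'+c\mathcal D\le0 .
\end{align}
For $\nu>0$ this bound is subcritical, so the smooth solution is global.

\emph{Decay.} The linear part of the system does not increase $|\widehat U(t,\xi)|$. Hence
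$$\|\widehat U(t)\|_{L^\infty}\le\mathcal M(t):=1+\|u_0\|_{L^1}+C\int_0^t(\mathcal E\mathcal D)^{1/2}dt'.$$
Splitting the frequencies gives $\|U\|_{L^2}^2\le C\mathcal M\|\nabla U\|_{L^2}$, and so $\mathcal E\le C\mathcal M\mathcal D^{1/2}$. Therefore
$$\mathcal M'\le C\mathcal M\mathcal D\mathcal E^{-1/2}\le-C\mathcal M(\mathcal E^{1/2})',$$
and $\mathcal M$ is bounded. Now \eqref{5b} gives $\mathcal E'\le-c\mathcal E^2$, which implies \eqref{decay}.

\emph{The $L^p$ bounds.} We have $\partial_t\tau-\Delta\tau=f:=D(u)+G$ and $\tau(0)=0$. The vorticity equation and Lemma \ref{CZ} give
\begin{align}\label{5c}
\|\omega(t)\|_{L^p}\le\|\omega_0\|_{L^p}+C\int_0^t\|\nabla^2\tau\|_{L^p}dt',\qquad\int_0^t\|\nabla^2\tau\|_{L^p}dt'\le Cp\,t^{1-\frac1p}\|f\|_{L^p((0,t)\times\R^2)} .
\end{align}
The following bounds are uniform on $[0,T]$. By \eqref{5b}, $f$ is bounded in $L^2+L^{3/2}$. The heat kernel estimates then bound $\tau$ in $W^{1,4}\subset L^\infty$. It follows that $f$ is bounded in $L^2$, hence $\nabla\tau$ in $L^8$, and so $\|f\|_{L^4}\le C_T(1+\|\omega\|_{L^4})$.

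By \eqref{5c} and Gronwall's lemma, $\omega$ and $f$ are bounded in $L^4$. Hence $u$ and $\nabla\tau$ are bounded in $L^\infty$, and
$$\|f\|_{L^p}\le C_Tp\,(1+\|\omega\|_{L^p})\qquad(p\ge4),$$
with $C_T$ independent of $p$. Inserting this in \eqref{5c} gives the bounds on $[0,T]$ by Gronwall's lemma. For $t\le1/(C_2p^2)$ it gives \eqref{5a} by absorption.

\emph{The limit $\nu\to0$.} By the Aubin--Lions lemma, a subsequence converges in $C([0,T];L^2_{loc})$ for every $T$, and the gradients converge weakly. This suffices to pass to the limit in the equations, the bounds and the symmetries. The limit has $\partial_tU\in L^2((0,T)\times\R^2)$. Thus $u\in C([0,T];L^2)$ and $\tau\in C([0,T];H^1)$. Finally $\omega\in C([0,T];L^p)$ by Lemma \ref{transport}, since
\begin{equation}\label{5d}
\partial_t\omega+u\cdot\nabla\omega=\curl\dv\tau .
\end{equation}
This proves \eqref{class}.
\end{proof}

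{\bf The proof of Theorem \ref{th2}:}
We may assume $1\le s<2$. Take $\ell_n=1/n!$. Then $q_n=1/(n+1)$ and $T_n\le C\ln n$, so the sequence is admissible. From now on $C$ may depend on $R$, but not on $n_0$, $n$ or $N$. Let
$$u_0=\sum_{n\ge n_0}M_n\ell_n(KV)(x/\ell_n),\qquad u_0^N=K\omega_0^N .$$
The $n$-th term is $O(R^n\ell_n^{2-s})$ in $H^s$, and $O(R^n\ell_n^{2/p})$ in $L^1\cap W^{1,p}$ for $2\le p<\infty$. The disturbance in \eqref{dataN} obeys the same bounds with $n=N$. Hence $u_0^N\to u_0$ in these spaces. For large $n_0$ we have $\|u_0\|_{H^s}\le\varepsilon_0$, and Proposition \ref{prop3} applies to every $u_0^N$. Let $(u^N,\tau^N)$ be the resulting $m$-fold solution.

We now check \eqref{defect} for $u^N$. By \eqref{5d} and Lemma \ref{transport}, the defect satisfies
$$\curl d=\omega^N-\sum_k\omega_k,\qquad\|\curl d(t)\|_{L^p}\le C\int_0^t\|\nabla^2\tau^N\|_{L^p}dt'.$$
Given $n\in[n_0,N]$, we choose the exponent
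$$p=\frac{2\ln n}{\ln R},\qquad\text{so that }R^p=n^2 .$$
The terms of \eqref{dataN} have disjoint supports. Hence
$$\|\omega_0^N\|_{L^p}\le C\Big(\sum_k\frac{n^{2k}}{(k!)^2}\Big)^{1/p}\le Ce^{2n/p}.$$
Since $e^nn!\le en^{n+1}$, it follows that $\ell_n^{-2/p}(1+\|\omega_0^N\|_{L^p})\le CR^n$. As $\bar t_n\le CR^{-n}\ln n$, the estimate \eqref{5a} applies up to $\bar t_n$ when $n_0$ is large. It gives
\begin{align}\label{5e}
\ell_n^{-2/p}\|\curl d(t)\|_{L^p}\le C\ln^3n\qquad(t\le\bar t_n).
\end{align}

The field $d$ is divergence free and lies in $H^1$, because each $\omega_k$ has compact support and integral zero. It is $m$-fold, so it vanishes at the origin. By Lemma \ref{CZ} and Morrey's inequality,
$$|d(t,x)|\le Cp\,|x|^{1-2/p}\|\curl d(t)\|_{L^p}.$$
Since $\ell_k\ge\ell_n$ for $k\le n$, we obtain \eqref{defect} with $\eta_n=CR^{-n}\ln^5n$. This sequence is allowed in Proposition \ref{prop2}, because $e^{BT_n}\le n^{CB}$.

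By \eqref{5e} we also have $|a_n(\curl d)|\le CR^{-n}\ln^3n$. For large $n_0$, Proposition \ref{prop2} therefore yields
\begin{align}\label{5f}
\max_{0\le t\le\bar t_n}|a_n(\omega^N(t))|\ge\varepsilon/5\qquad(n_0\le n\le N).
\end{align}

The bounds of Proposition \ref{prop3} are uniform in $N$. As in its proof, a subsequence converges to a solution $(u,\tau)$ with data $(u_0,0)$, which satisfies \eqref{class} and \eqref{decay}. The vorticities converge weakly in $L^2$, uniformly on bounded time intervals. Each $a_n$ is a bounded functional on $L^2$. So \eqref{5f} holds for $\omega=\curl u$ and all $n\ge n_0$.

Both the system and the data $(u_0,0)$ are invariant under rotations. Rotating $(u,\tau)$ by an angle $\varphi$ therefore gives another solution with the same data, and multiplies $a_n(\omega(t))$ by $e^{-im\varphi}$. By \eqref{5f}, the solutions with $\varphi\in[0,2\pi/m)$ are pairwise different on each interval $[0,\bar t_n]$, and $\bar t_n\to0$.

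Finally, omit the disturbance in \eqref{dataN}. The same limit then produces a rotation invariant solution. All $a_n$ vanish on it, so it differs from each of the others on every $[0,\bar t_n]$.
\hfill$\Box$

\medskip
We also justify Remark \ref{rem1}. Let $(u_1,\tau_1)$ be the solution of Theorem \ref{th1}, and let $(u_2,\tau_2)$ be a solution in the class \eqref{class} with the same data. Denote their difference by $(v,\varsigma)$. In the $L^2$ estimate the linear coupling terms cancel. We integrate by parts in $\langle Q(\nabla v,\tau_2),\varsigma\rangle$ and absorb $\nabla\varsigma$ by the diffusion. This gives
$$\frac d{dt}\|(v,\varsigma)\|_{L^2}^2\le C\big(1+\|\nabla(u_1,\tau_1)\|_{L^\infty}+\|\tau_2\|_{W^{1,\infty}}^2\big)\|(v,\varsigma)\|_{L^2}^2,$$
and so the two solutions coincide.

\section{Non-uniqueness for the Euler equation}
For \eqref{euler} the defect is zero. We can therefore separate the scales much further, which lowers the singularity of the data to a power of the logarithm.

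\medskip
{\bf The proof of Theorem \ref{th3}:}
Take $\ell_n=\exp(-R^{n/\gamma})$, so that $M_n=\ln^\gamma(1/\ell_n)$. Then $\ln(1/q_n)=(R^{1/\gamma}-1)R^{n/\gamma}$. Since $\gamma>1$, the series defining $\bar t_n$ converges, and $T_n=C_\gamma R^{n/\gamma}$. Thus the sequence is admissible. For large $n_0$, the vorticity \eqref{data} satisfies \eqref{log}, and its velocity is a circular flow supported in the unit disc. Moreover $\omega_0^N\to\omega_0$ in $L^p$ for $1\le p<\infty$, and $K\omega_0^N\to K\omega_0$ in $L^2$.

Let $\omega^N$ be the global smooth solution of \eqref{euler} with the datum \eqref{dataN}, see \cite{MB}. It is $m$-fold by uniqueness, and its defect vanishes. Proposition \ref{prop2} with $\eta_n=0$ gives \eqref{5f}.

The energy and the $L^p$ norms of $\omega^N$ are conserved. Hence $u^N$ is bounded in $L^\infty(0,\infty;W^{1,p})$ for $2\le p<\infty$, and the supports of $\omega^N$ spread with a uniformly bounded speed. A subsequence converges, as in Section 5, to a weak solution $u$ with datum $u_0$ which satisfies \eqref{5f} for all $n\ge n_0$.

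By Lemma \ref{transport}, the vorticity of $u$ is transported by a measure preserving flow and is continuous in $L^p$. Since $u\cdot\nabla u\in L^\infty(0,\infty;L^2)$, the velocity is Lipschitz in time with values in $L^2$, and the energy is conserved. The rotations of $u$ by the angles in $[0,2\pi/m)$ differ from each other, and from the steady solution, on every interval $[0,\bar t_n]$.

For the last assertion, let $u_0=\Xi(r)x^\perp$ satisfy \eqref{log} with $\gamma=1$. From $\Xi=r^{-2}\int_0^r\omega_0r'dr'$ and $r\Xi'=\omega_0-2\Xi$, we get $|\nabla u_0|\le C\ln(e/|x|)$ in the unit disc. Hence $\|\nabla u_0\|_{L^p}\le Cp$, and the argument of \cite{Y63} applies. Indeed, if $u$ is a solution in the stated class and $v=u-u_0$, then
$$\frac d{dt}\|v\|_{L^2}^2\le2\int|\nabla u_0||v|^2dx\le Cp\,\|v\|_{L^\infty}^{2/p}\|v\|_{L^2}^{2-2/p}.$$
Thus $\|v(t)\|_{L^2}^2\le(Ct)^p\sup_{t'\le t}\|v\|_{L^\infty}^2$. Letting $p\to\infty$ shows that $v=0$ for $t<1/C$. Repeating the argument gives $v=0$ for all times.
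\hfill$\Box$

\phantomsection
\addcontentsline{toc}{section}{\refname}
\end{document}
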